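\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof.} }
\def\qed{\hfill\rule{4pt}{7pt}\medskip}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title{Rainbow matchings and list edge-colorings in uniform hypergraphs\\ beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\ge 2$ be fixed. We show that the edges of every $k$-uniform hypergraph with $n$ vertices and maximum degree $\Delta$ can be properly colored from arbitrary lists of size $\Delta+O(n^{k-2}\log^5 n)$. We also show that every family of $D$-regular $k$-uniform hypergraphs on the same $n$ vertices has a rainbow matching, provided that it has at most $n/k-Cn^{k-1}\log^2 n/D$ members. Both error terms are best possible up to the logarithmic factors.

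For graphs, we obtain the List Edge Coloring Conjecture up to an additive term $O(\log^4\Delta\log n)$, compared with $O(\sqrt{\Delta}\log^4\Delta)$ in the theorem of Molloy and Reed. It follows that the conjecture holds for almost all graphs. Our proofs use a random greedy process that repairs a fractional perfect matching exactly after every step.
\end{abstract}

\section{Introduction}

A \emph{$k$-graph} is a hypergraph in which every edge has $k$ vertices. If repeated edges are allowed, we call it a \emph{$k$-multigraph}. We write $\Delta_j(H)$ for the largest number of edges of $H$ containing a common set of $j$ vertices, so $\Delta(H):=\Delta_1(H)$ is the maximum degree. A \emph{rainbow matching} for a family $\{F_1,\ldots,F_r\}$ of $k$-graphs consists of pairwise disjoint edges $e_1\in E(F_1),\ldots,e_r\in E(F_r)$. Throughout, $k\geq 2$ is fixed, implicit constants depend only on $k$, and logarithms are natural.

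R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS} found the minimum co-degree that forces a perfect matching in a large $k$-graph. Lu, Wang, and Yu \cite{LWY} proved that the same condition, imposed on each of $n/k$ $k$-graphs on $n$ vertices, forces a rainbow perfect matching, and they asked which other matching theorems have rainbow versions. Below this threshold, parity can rule out a perfect matching even when a fractional one exists. We study how much can be lost in passing from fractional to integral rainbow matchings, at any density.

The best known instance of this question is list edge-coloring. The \emph{list chromatic index} $\chi'_\ell(H)$ is the least $q$ with the following property: whenever each edge $e$ is given a list $L(e)$ of $q$ colors, the edges can be colored from their lists so that intersecting edges get different colors.

\medskip
\textbf{Observation}. For $e\in E(H)$, let $F_e$ be the $k$-graph with edges $e\times\{c\}$, $c\in L(e)$. The proper colorings of $H$ from the lists are exactly the rainbow matchings for $\{F_e: e\in E(H)\}$.
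\medskip

The List Edge Coloring Conjecture asserts that $\chi'_\ell(G)$ equals the chromatic index $\chi'(G)$ for every multigraph $G$. By Vizing's theorem \cite{Viz}, it predicts $\chi'_\ell(G)\le\Delta+1$ for simple graphs. Galvin \cite{Gal} proved the conjecture for bipartite multigraphs. Building on the nibble method of R\"odl \cite{Rod} and on work of Pippenger and Spencer \cite{PS}, Kahn \cite{Kahn} showed that $\chi'_\ell(H)=(1+o(1))\Delta$ for $k$-graphs with $\Delta_2=o(\Delta)$. H\"aggkvist and Janssen \cite{HJ} obtained the error term $O(\Delta^{2/3}\sqrt{\log\Delta})$ for graphs. To our knowledge, the following bound has remained the best one for graphs.

\begin{theorem}[Molloy and Reed \cite{MR}]\label{MR}
Every $k$-graph $H$ with maximum degree $\Delta\ge2$ satisfies
$\chi'_\ell(H)\le \Delta+O\big(\Delta\,(\Delta_2(H)/\Delta)^{1/k}\log^4\Delta\big)$.
\end{theorem}

For the ordinary chromatic index and $k\ge3$, Kang, K\"uhn, Methuku, and Osthus \cite{KKMO} increased the exponent $1/k$ by a small constant. Extending work of Vu \cite{Vu}, Gould and Kelly \cite{GK} gave bounds for matchings and list colorings that use the whole sequence $\Delta_2,\ldots,\Delta_k$. See \cite{DP} for a form of the nibble that yields rainbow matchings.

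None of these error terms is smaller than $\sqrt{\Delta\Delta_2}$, which is how much a degree can fluctuate when random vertices are deleted. Exact results are known for special classes, such as regular hypergraphs of large minimum co-degree \cite{CGL} and random $3$-graphs \cite{CFSS}.

Our main result passes this square-root barrier with no structural assumption. For a $k$-multigraph $H$ with maximum degree $\Delta$, put
\[
\mu(H):=\max_{2\le j\le k}\ \Delta\left(\frac{\Delta_j(H)}{\Delta}\right)^{1/(j-1)}.
\]
When $k=2$, this is the largest multiplicity of an edge, as in Vizing's bound $\chi'\le\Delta+\mu$.

\begin{theorem}\label{main}
For every $k\ge2$ there is a constant $C$ such that every $k$-multigraph $H$ with $m$ edges and maximum degree $\Delta\ge 2$ satisfies
\[
\chi'_\ell(H)\le \Delta+C\mu(H)\log^4\Delta\,\log m.
\]
\end{theorem}

\begin{corollary}\label{cor-list}
Let $H$ be a $k$-graph with $n$ vertices and maximum degree $\Delta\ge2$.
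\begin{itemize}
\item[(i)] If $k=2$ then $\chi'_\ell(H)\le\Delta+O(\log^4\Delta\log n)$.
\item[(ii)] $\chi'_\ell(H)\le\Delta+O(n^{k-2}\log^5n)$.
\item[(iii)] $\chi'_\ell(H)\le\Delta+O\big(\Delta(\Delta_2(H)/\Delta)^{1/(k-1)}\log^5n\big)$. In particular, every Steiner triple system of order $n$ has list chromatic index at most $n/2+O(\sqrt n\log^5n)$.
\end{itemize}
\end{corollary}

Part (i) improves Theorem~\ref{MR} for all graphs with $\exp(o(\sqrt\Delta))$ vertices. It also gives the list version of a theorem of Erd\H{o}s and Wilson \cite{EW}.

\begin{corollary}\label{cor-random}
All but a $o(1)$ proportion of the graphs $G$ on $n$ labeled vertices satisfy $\chi'_\ell(G)=\chi'(G)=\Delta(G)$.
\end{corollary}

Our second theorem concerns arbitrary families. If $w_i$ is a probability distribution on $E(F_i)$ and $S$ is a set of vertices, let $w_i(S)$ be the probability that an edge drawn from $w_i$ contains $S$.

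\begin{theorem}\label{rainbow}
For every $k\ge2$ there is a constant $C$ such that the following holds. Let $F_1,\ldots,F_r$ be $k$-graphs with $m\geq2$ edges in total, let $w_i$ be a probability distribution on $E(F_i)$, and let $\varepsilon>0$. Suppose that
\begin{itemize}
\item[(i)] $\sum_i w_i(\{v\})\le 1-C\varepsilon\log^2m$ for every vertex $v$,
\item[(ii)] $\sum_i w_i(S)\le\varepsilon^{|S|-1}$ whenever $2\le |S|\le k$, and
\item[(iii)] $w_i(S)\le\varepsilon^{|S|}$ for every $i$ whenever $1\le|S|\le k$.
\end{itemize}
Then $\{F_1,\ldots,F_r\}$ has a rainbow matching.
\end{theorem}

\begin{corollary}\label{cor-regular}
For every $k\ge2$ there is a constant $C$ such that the following holds. If $F_1,\ldots,F_r$ are $D$-regular $k$-graphs on the same $n$ vertices, where $D\geq 1$ and $r\le n/k-Cn^{k-1}\log^2n/D$, then $\{F_1,\ldots,F_r\}$ has a rainbow matching.
\end{corollary}

A parity construction shows that only the logarithms can be improved in Corollary~\ref{cor-list}(ii) and Corollary~\ref{cor-regular}. Let $q\ge3$ be odd and let $kq$ divide $n$. Split $2n/k$ of the vertices into groups of size $q$, and let $B$ be the set of the other vertices. The edges are the $k$-sets consisting of two vertices from one group and $k-2$ vertices from $B$. This $k$-graph is regular of degree $D=(q-1)\binom{|B|}{k-2}$. Every matching misses a vertex of each group, so it has at most $(1-1/q)n/k=n/k-\Omega(n^{k-1}/D)$ edges. Hence the chromatic index is at least $Dq/(q-1)=D+\Omega(n^{k-2})$. As $q$ varies, $D$ takes every order of magnitude from $n^{k-2}$ to $n^{k-1}$.

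To prove the theorems, we encode the family as a $(k+1)$-graph with one new vertex for each member, as in \cite{LWY}. We select edges at random according to a fractional perfect matching. After each selection, we solve a least-squares problem to restore every vertex weight to exactly one, so degree fluctuations never build up. The least-squares problem may be badly conditioned. The key point is that the selections create little noise in precisely the directions that are hard to correct. For Theorem~\ref{main} we also use only half of the remaining colors at a time, which keeps the individual weights small.

Several ingredients have precedents. Weights that evolve as martingales are used in online edge-coloring \cite{BSVW} and in localization schemes \cite{CE}. Least-squares corrections drive the Gram--Schmidt walk in discrepancy theory \cite{BDGL}. Colors are reserved for a final step in \cite{MR}.

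Section 2 contains the estimates for a single correction, and Section 3 analyzes the random process. Theorem~\ref{rainbow} is proved in Section 4 and Theorem~\ref{main} in Section 5. In Section 6 we deduce the corollaries and state some open problems.

\section{Properties of flat systems}

A \emph{system} is a hypergraph on a finite vertex set $U$, partitioned into $X$ and $P$, with a positive weight $w_g$ on each edge $g$, such that
\begin{itemize}
\item each edge is either a \emph{loop}, which consists of one vertex, or a \emph{proper edge}, which consists of one vertex of $X$ and $k$ vertices of $P$;
\item each $p\in P$ has a loop, whose weight we denote by $s_p$; and
\item $\sum_{g\ni u}w_g=1$ for every $u\in U$.
\end{itemize}
For distinct $u,v\in U$, let $d(u,v)$ be the total weight of the edges containing both, and put $d(v,v)=0$. Then $\sum_u d(v,u)\le k$. The system is \emph{$\alpha$-flat} if
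\[
d(u,p)\le\alpha s_p\qquad\text{for all }u\in U\text{ and }p\in P.
\]
No edge contains two vertices of $X$, so flatness implies $d(u,v)\le\alpha$ for all $u,v\in U$.

In this section we fix an $\alpha$-flat system, where $\alpha$ is sufficiently small in terms of $k$. For $y\in\mathbb R^U$ and $S,f\subseteq U$, write
\[
y(S):=\sum_{u\in S}y_u,\qquad Q_f(y):=\sum_{g:\,g\cap f=\emptyset}w_g\,y(g)^2 .
\]
The first lemma says that $Q_f$ controls the average of $|y|$ over any neighborhood.

\begin{lemma}\label{average}
Let $f$ be a proper edge or the empty set, and let $y\in\mathbb R^U$ vanish on $f$. Then, for every $v\in U$,
\[
\sum_{u\in U}d(v,u)|y_u|=O\Big(\sqrt{\alpha Q_f(y)}\Big).
\]
Moreover, $Q_f(y)>0$ unless $y=0$.
\end{lemma}

\pf Write $Q=Q_f(y)$. The loops give $\sum_{p\in P}s_py_p^2\le Q$. By the Cauchy--Schwarz inequality and flatness, every $v\in U$ satisfies
\begin{equation}\label{eq:P}
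\sum_{p\in P}d(v,p)|y_p|\le\Big(\sum_{p\in P}\frac{d(v,p)^2}{s_p}\Big)^{1/2}Q^{1/2}\le\sqrt{k\alpha Q}.
\end{equation}

Let $x\in X\setminus f$. The edges $g$ that contain $x$ and avoid $f$ have total weight at least $1-(k+1)\alpha\ge1/2$. Each of them satisfies $|y_x|\le|y(g)|+\sum_{p\in g\cap P}|y_p|$. Averaging over these edges and applying \eqref{eq:P} at $x$, we obtain
\begin{equation}\label{eq:X}
|y_x|\le2\sum_{g\ni x,\ g\cap f=\emptyset}w_g|y(g)|+2\sqrt{k\alpha Q}.
\end{equation}
Each edge has at most one vertex in $X$. So, by Cauchy--Schwarz again,
\[
\sum_{x\in X}d(v,x)|y_x|\le2\Big(\sum_{x\in X}d(v,x)^2\Big)^{1/2}Q^{1/2}+2k\sqrt{k\alpha Q}\le(2k+2)\sqrt{k\alpha Q}.
\]
Together with \eqref{eq:P}, this proves the first assertion. If $Q=0$, then $y$ vanishes on $P$ because of the loops, and on $X$ by \eqref{eq:X}. \qed

Suppose that we delete the vertices of a proper edge $f$, along with all edges meeting $f$. A vertex $v\notin f$ then loses weight
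\begin{equation}\label{eq:xi}
\xi^f_v:=\sum_{g\ni v,\ g\cap f\ne\emptyset}w_g\ \le\ \sum_{u\in f}d(u,v)\ \le\ (k+1)\alpha .
\end{equation}
Let $z^f\in\mathbb R^U$ be the vector that vanishes on $f$ and satisfies
\begin{equation}\label{eq:z}
\sum_{g\ni v,\ g\cap f=\emptyset}w_g\,z^f(g)=\xi^f_v\qquad\text{for all }v\in U\setminus f.
\end{equation}
The coefficient matrix of \eqref{eq:z} is the matrix of $Q_f$ on $\mathbb R^{U\setminus f}$. It is positive definite by Lemma~\ref{average}, so $z^f$ exists and is unique.

To \emph{select} $f$ means to make the above deletion and then to replace each remaining weight $w_g$ by $w_g(1+z^f(g))$. The next lemma is the central estimate of the paper.

\begin{lemma}\label{correction}
For every $v\in U$ we have
\[
\max_f|z^f_v|=O(\alpha)\qquad\text{and}\qquad\sum_f w_f\,(z^f_v)^2=O(\alpha),
\]
where $f$ ranges over the proper edges. In particular, selecting a proper edge produces a system.
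\end{lemma}

\pf Fix $f$, and write $z=z^f$ and $\xi=\xi^f$. Multiply \eqref{eq:z} by $z_v$ and sum over $v$. By \eqref{eq:xi} and Lemma~\ref{average},
\[
Q_f(z)=\sum_{v\notin f}\xi_vz_v\le\sum_{u\in f}\sum_v d(u,v)|z_v|=O\Big(\sqrt{\alpha Q_f(z)}\Big).
\]
Hence $Q_f(z)=O(\alpha)$. Applying Lemma~\ref{average} once more, we see that
\[
b^f_v:=\sum_u d(v,u)z_u=O(\alpha)\qquad\text{for every }v\in U.
\]
The weights at $v$ sum to one, so $\sum_{g\ni v}w_gz(g)=z_v+b^f_v$. Thus, for $v\notin f$, we can rewrite \eqref{eq:z} as
\begin{equation}\label{eq:zv}
z_v=\xi_v+\sum_{g\ni v,\ g\cap f\ne\emptyset}w_gz(g)-b^f_v .
\end{equation}
It follows that $\|z\|_\infty\le O(\alpha)+(k+1)^2\alpha\|z\|_\infty$, which proves the first bound. In particular $|z(g)|\le1/2$ for every edge $g$. So the new weights are positive, and by \eqref{eq:z} they sum to one at every remaining vertex.

For the second bound, fix $v$ and let $f$ vary. If $v\in f$ then $z^f_v=0$. Otherwise \eqref{eq:zv} gives $|z^f_v|\le2\xi^f_v+|b^f_v|$. The edges meeting a given edge have total weight at most $k+1$, so $\sum_{f\not\ni v}w_f\xi^f_v\le k+1$. By \eqref{eq:xi}, we get $\sum_{f\not\ni v}w_f(\xi^f_v)^2=O(\alpha)$. It remains to show that $\sum_fw_f(b^f_v)^2=O(\alpha)$.

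Since $Q_\emptyset$ is positive definite, there is $\phi\in\mathbb R^U$ such that
\[
\sum_{g\ni u}w_g\phi(g)=d(v,u)\qquad\text{for all }u\in U.
\]
This vector does not depend on $f$. We have $Q_\emptyset(\phi)=\sum_ud(v,u)\phi_u$, so Lemma~\ref{average} gives $Q_\emptyset(\phi)=O(\alpha)$. The definition of $\phi$ also gives
\[
b^f_v=\sum_gw_g\phi(g)z^f(g).
\]
By \eqref{eq:z}, the edges avoiding $f$ contribute
\[
\sum_{u\notin f}\phi_u\xi^f_u=\sum_{g\cap f\neq\emptyset}w_g\,\phi(g\setminus f)=\sum_{g\cap f\ne\emptyset}w_g\,\phi(g)-\phi(f)
\]
to this sum. The last equality holds because the weights at each vertex of $f$ sum to one. Since $|z^f(g)|\le 1$ for all $g$, we conclude that
\[
|b^f_v|\le|\phi(f)|+2\sum_{g\cap f\ne\emptyset}w_g|\phi(g)| .
\]
By Cauchy--Schwarz, $(b^f_v)^2\le2\phi(f)^2+8(k+1)\sum_{g\cap f\neq\emptyset}w_g\phi(g)^2$. Therefore
\[
\sum_fw_f(b^f_v)^2\le\big(2+8(k+1)^2\big)Q_\emptyset(\phi)=O(\alpha),
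\]
as required. \qed

\section{Selecting edges at random}

In this section we start from a system with at most $m^3$ edges, where $m$ is sufficiently large. Given $T\ge1$, $0<\eta\le1/10$, and $\varepsilon>0$, we set
\begin{equation}\label{eq:par}
\alpha:=\frac{\gamma\eta^2}{T\log m},\qquad\delta:=\frac{8\varepsilon}{\alpha},
\end{equation}
where $\gamma=\gamma(k)>0$ is a sufficiently small constant. We assume that $\delta\le 1$ and that initially $s_p\ge\delta$ for all $p\in P$.

Some proper edges are declared \emph{active}. All other edges, including the loops, are \emph{passive}. Put $a_g=1$ if $g$ is active and $a_g=0$ otherwise. A vertex, edge, or vertex set is \emph{live} if none of its vertices has been deleted. From now on, $f$ ranges over the live active edges. For a live vertex set $S$, let
\[
\kappa_S:=\sum_{f\cap S\ne\emptyset}w_f,\qquad W_S:=\sum_{f\supseteq S}w_f ,
\]
and write $\kappa_u$ for $\kappa_{\{u\}}$.

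The process runs in continuous time. Each live active edge $f$ is selected at rate $w_f$. Between selections, the weight of each live edge follows the equation
\begin{equation}\label{eq:ode}
\frac{dw_g}{dt}=w_g\Big(\kappa_g-a_g-\sum_{f\cap g=\emptyset}w_f\,z^f(g)\Big),
\end{equation}
where $z^f$ is computed from the current weights by \eqref{eq:z}. This drift would make each $w_g$ a martingale if selected edges were given weight one and all other deleted edges weight zero.

The drift keeps all vertex weights equal to one. Indeed, let $\ell_v=\sum_{g\ni v}w_g$ and sum \eqref{eq:ode} over $g\ni v$. The terms with $v\notin f$ cancel by \eqref{eq:z}. What remains is $d\ell_v/dt=\kappa_v(\ell_v-1)$.

For a live vertex $u$ and a live set $S$, define
\[
\lambda_u(t):=\exp\int_0^t\kappa_u,\qquad
\theta(t):=\min\{\e^t,2/\delta\},\qquad
\rho_S(t):=\frac{\theta_S(t)}{\prod_{u\in S}\lambda_u(t)},
\]
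where $\theta_S(t)=\theta(t)$ if $S\subseteq P$, and $\theta_S(t)=\e^t$ otherwise. Note that $1\le\lambda_u(t)\le\e^t$.

Fix a family $\mathcal S$ of vertex sets, each contained in an active edge, such that $W_S(0)\le\varepsilon^{|S|-1}$ for $S\in\mathcal S$. A time $t$ is \emph{good} if
\begin{itemize}
\item[(A)] $\big|\log w_g(t)-\log w_g(0)-\int_0^t(\kappa_g-a_g)\big|<\eta$ for every live edge $g$, and
\item[(B)] $\rho_S(t)W_S(t)<4\varepsilon^{|S|-1}$ for every live $S\in\mathcal S$.
\end{itemize}
Time $0$ is good. We stop at the first time that is not good, or at time $T$ if that comes first.

In our applications, the system will be $\alpha$-flat at every good time. The process is then well defined up to and including the stopping time. Indeed, there are finitely many selections, and each produces a system by Lemma~\ref{correction}. Whether $Q_f$ is positive definite depends only on the set of live edges, so the right side of \eqref{eq:ode} is a smooth function of positive weights. Finally, (A) keeps each live weight between $\e^{-T-1}w_g(0)$ and $1$.

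We record two consequences of (A). Applying it to the loop at a live $p\in P$ and using $s_p\le1$, we see that at good times
\begin{equation}\label{eq:slack}
s_p\ge\delta\lambda_p/2\qquad\text{and}\qquad\lambda_p\le\theta .
\end{equation}
Since $\kappa_g\le\sum_{u\in g}\kappa_u$, every live active edge $g$ satisfies, at good times,
\begin{equation}\label{eq:active}
w_g(t)\le\e^{\eta-t}\,w_g(0)\prod_{u\in g}\lambda_u(t).
\end{equation}

We need the continuous-time version of Freedman's inequality; see \cite[Lemma 2.1]{vdG}.

\begin{lemma}\label{freedman}
Let $M$ be a right-continuous martingale with $M(0)=0$. Suppose that its jumps have size at most $b$ and that its predictable quadratic variation on $[0,T]$ is at most $V$. Then, for $a>0$,
\[
\mathbb P\Big[\sup_{t\le T}|M(t)|\ge a\Big]\le2\exp\Big(-\frac{a^2}{2(V+ab)}\Big).
\]
\end{lemma}

\begin{lemma}\label{process}
Suppose that at every good time
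\begin{itemize}
\item[(i)] the system is $\alpha$-flat, and
\item[(ii)] $\rho_SW_{S\cup\{u\}}\le\alpha\varepsilon^{|S|-1}$ for every live $S\in\mathcal S$ and every live $u\notin S$.
\end{itemize}
Then, with probability at least $1/2$, every time in $[0,T]$ is good.
\end{lemma}

\pf We attach a martingale to each edge $g$ and to each $S\in\mathcal S$, as follows. Given numbers $J^f$ determined by the history of the process, let $M(t)$ be the sum of $J^f$ over the selections made up to time $t$, minus $\int_0^t\sum_fw_fJ^f$. We freeze $M$ when the process stops. Then $M$ is a martingale with predictable quadratic variation $\int_0^t\sum_fw_f(J^f)^2$. In each case we will check that
\begin{equation}\label{eq:J}
\max_f|J^f|=O(\alpha)\qquad\text{and}\qquad\sum_fw_f(J^f)^2=O(\alpha)
\end{equation}
before the process stops. By continuity, these bounds also cover a selection made at the stopping time.

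\medskip
\textit{Edges.} For an edge $g$, let $J^f=\log(1+z^f(g))$ if $g$ is live and $f\cap g=\emptyset$, and let $J^f=0$ otherwise. Denote the martingale by $M_g$. Lemma~\ref{correction} gives \eqref{eq:J}. While $g$ is live, \eqref{eq:ode} yields
\[
\log\frac{w_g(t)}{w_g(0)}-\int_0^t(\kappa_g-a_g)=M_g(t)+\int_0^t\sum_{f\cap g=\emptyset}w_f\big(\log(1+z^f(g))-z^f(g)\big).
\]
The last integral is $O(\alpha T)$, so its absolute value is less than $\eta/2$. Thus (A) holds for $g$ whenever $|M_g(t)|<\eta/2$.

\medskip
\textit{Sets.} Let $S\in\mathcal S$ be live, and let $\mathcal B$ be the set of live active edges containing $S$. Selecting an edge $f$ disjoint from $S$ changes $W_S$ by $Z^f-K^f$, where
\[
Z^f:=\sum_{g\in\mathcal B,\ g\cap f=\emptyset}w_gz^f(g),\qquad K^f:=\sum_{g\in\mathcal B,\ g\cap f\ne\emptyset}w_g .
\]
Put $\beta=\rho_S/\varepsilon^{|S|-1}$ and $J^f=\beta(Z^f-K^f)$. If $f$ meets $S$, or if $S$ is no longer live, put $J^f=0$. Denote the martingale by $M_S$.

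At good times we have $\beta W_S\le4$. By Lemma~\ref{correction} and Cauchy--Schwarz, $\beta|Z^f|=O(\alpha)$ and
\[
\sum_{f\cap S=\emptyset}w_f(\beta Z^f)^2\le\beta^2W_S\sum_{g\in\mathcal B}w_g\sum_fw_fz^f(g)^2=O(\alpha).
\]
By (ii), $\beta K^f\le\beta\sum_{u\in f}W_{S\cup\{u\}}\le(k+1)\alpha$. Also,
\[
\sum_{f\cap S=\emptyset}w_f\beta K^f\le(k+1)\beta W_S=O(1).
\]
These estimates give \eqref{eq:J}.

Summing \eqref{eq:ode} over $g\in\mathcal B$, we find that between selections
\[
\frac{dW_S}{dt}=(\kappa_S-1)W_S-\sum_{f\cap S=\emptyset}w_f(Z^f-K^f).
\]
The function $\beta$ is continuous, and its logarithmic derivative is at most $1-\sum_{u\in S}\kappa_u\le1-\kappa_S$. Hence, while $S$ is live,
\[
\beta(t)W_S(t)\le\beta(0)W_S(0)+M_S(t)\le1+M_S(t).
\]
Thus (B) holds for $S$ whenever $|M_S(t)|<\eta/2$.

\medskip
By \eqref{eq:J} and Lemma~\ref{freedman}, the probability that a given one of these martingales ever reaches $\eta/2$ in absolute value is at most $2\exp(-\Omega(\eta^2/(\alpha T)))$. This is at most $m^{-4}$ when $\gamma$ is small. There are $O(m^3)$ martingales, so with probability at least $1/2$ none of them reaches $\eta/2$. In that event the stopping time is itself good, and so it equals $T$. \qed

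\section{Rainbow matchings}

In our first application, every proper edge is active and the vertices of $X$ have no loops.

\medskip
\noindent{\bf Proof of Theorem~\ref{rainbow}.} By (iii) we have $\varepsilon\ge m^{-1/k}$, and by (i) we have $C\varepsilon\log^2m\le1$. So $m$ is large if $C$ is large. Take $\eta=1/10$ and $T=2\log m$, and define $\alpha,\delta$ by \eqref{eq:par}. For large $C$, we have $\delta\le C\varepsilon\log^2m$.

Let $X=\{x_1,\ldots,x_r\}$ be a set of new vertices, and let $P$ be the union of all edges of $F_1,\ldots,F_r$. For each $e\in E(F_i)$ with $w_i(e)>0$, take an active edge $\{x_i\}\cup e$ of weight $w_i(e)$. At each $p\in P$, add a loop that brings the total weight to one. By (i), this is a system with $s_p\ge\delta$ for all $p$. It has at most $(k+1)m\le m^3$ edges.

By (ii) and (iii), $W_S(0)\le\varepsilon^{|S|-1}$ whenever $2\le|S|\le k+1$. Let $\mathcal S$ consist of the sets $S$ with $2\le|S|\le k$ that lie in a proper edge.

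Consider a good time $t$. Each live $x\in X$ has $\kappa_x=1$ throughout, so $\lambda_x=\e^t$. Using (B) for $|S|\le k$ and \eqref{eq:active} for $|S|=k+1$, we get
\begin{equation}\label{eq:all}
\rho_SW_S\le4\varepsilon^{|S|-1}\qquad\text{for all live }S\text{ with }2\le|S|\le k+1.
\end{equation}

Let $u$ and $p\in P$ be distinct live vertices. Whether $u\in X$ or $u\in P$, we have $\lambda_u\le\theta_{\{u,p\}}$. So \eqref{eq:all} and \eqref{eq:slack} give
\[
d(u,p)=W_{\{u,p\}}\le4\varepsilon\lambda_p\le8\varepsilon s_p/\delta=\alpha s_p .
\]
Hence the system is $\alpha$-flat.

Next let $S\in\mathcal S$ and $u\notin S$ be live, with $W_{S\cup\{u\}}>0$. If $u\in P$, then $\rho_S/\rho_{S\cup\{u\}}=\lambda_u$. If $u\in X$, then $S\subseteq P$ and this ratio equals $\theta$. In both cases it is at most $2/\delta$, so by \eqref{eq:all},
\[
\rho_SW_{S\cup\{u\}}\le(2/\delta)\,4\varepsilon^{|S|}=\alpha\varepsilon^{|S|-1}.
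\]

By Lemma~\ref{process}, the process reaches time $T$ with probability at least $1/2$. While it runs, each live $x_i$ is deleted at rate one. So the probability that it reaches time $T$ with some $x_i$ still live is at most $r\e^{-T}\le1/m$. With positive probability, therefore, the selected edges cover $X$. They are pairwise disjoint, so they give a rainbow matching. \qed

\section{List edge-colorings}

If we applied Theorem~\ref{rainbow} to the family in the Observation, condition (iii) would force an error term of order at least $\Delta^{1-1/k}$. To avoid this, we work in phases. In each phase half of the remaining colors are passive, so a vertex of $X$ survives with probability about $1/2$ or more. This keeps the factors $\lambda_x$ bounded.

Fix a $k$-multigraph $H$ with $m$ edges and maximum degree $\Delta$, and write $\mu=\mu(H)\geq 1$. Greedy coloring gives $\chi'_\ell(H)\le k\Delta$. Hence we may assume that $\Delta$, and so $m$, is large. Put
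\[
\eta:=\frac1{\log\Delta},\qquad T:=(k+1)\log\Delta,
\]
and define $\alpha$ by \eqref{eq:par}.

In the next two lemmas, every edge $e$ has a list $L_0(e)$ of exactly $\Delta$ colors, and one color $c_0$ belongs to all the lists. We never use $c_0$ on an edge. Its weights will serve to bound the degrees of the uncolored subgraph. Let $\mathcal C$ be the union of the lists.

An \emph{$(\omega,\sigma)$-weighting} of a subgraph $G\subseteq H$ is a function $w:E(G)\times\mathcal C\to[0,\omega]$ such that $w(e,c)=0$ for $c\notin L_0(e)$,
\[
\sum_{e\ni v}w(e,c)\le1\ \text{ for all }v\text{ and }c,\qquad\text{and}\qquad1-\sigma\le\sum_cw(e,c)\le1\ \text{ for all }e.
\]

\begin{lemma}\label{phase}
Let $w$ be an $(\omega,\sigma)$-weighting of $G\subseteq H$, where $\sigma\geq 0$, $\omega\ge1/\Delta$, and $\delta:=8\mu\omega/\alpha\le\eta$. Then there are a set $\mathcal C_1\subseteq\mathcal C\setminus\{c_0\}$, a proper coloring of some edges of $G$, and a $\big(2\e^{5\eta}\omega,\ 2\e^{5\eta}(\sigma+2\delta)\big)$-weighting $w'$ of the uncolored subgraph, such that
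\begin{itemize}
\item[(i)] each colored edge $e$ receives a color $c\in\mathcal C_1$ with $w(e,c)>0$,
\item[(ii)] $w'(e,c)=0$ whenever $c\in\mathcal C_1$ or $w(e,c)=0$, and
\item[(iii)] $w'(e,c_0)\ge2\e^{-9\eta-\sigma}w(e,c_0)$ for every uncolored edge $e$.
\end{itemize}
\end{lemma}

\pf Let $\varepsilon=\mu\omega$, so that $\delta$ agrees with \eqref{eq:par}. Note that $\omega\le\alpha$ and $\delta\ge8/\Delta$.

Put each color other than $c_0$ in $\mathcal C_1$ independently with probability $1/2$. For each edge $e$ we have $\sum_cw(e,c)^2\le\alpha$ and $w(e,c_0)\le\eta$. By Hoeffding's inequality, the estimate
\begin{equation}\label{eq:half}
\Big|\sum_{c\in\mathcal C_1}w(e,c)-\frac12\sum_{c\in\mathcal C}w(e,c)\Big|\le\eta
\end{equation}
fails with probability at most $2\exp(-\eta^2/(2\alpha))<1/m$. Fix $\mathcal C_1$ so that \eqref{eq:half} holds for every $e\in E(G)$.

We now build a system. Let $X=\{x_e:e\in E(G)\}$. Whenever $w(e,c)>0$, take a proper edge
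\[
g_{e,c}:=\{x_e\}\cup(e\times\{c\})
\]
of weight $(1-\delta)w(e,c)$, and make it active exactly when $c\in\mathcal C_1$. Let $P$ be the set of pairs $(v,c)$ occurring in these edges. At each vertex of $X\cup P$, add a loop that brings the total weight to one. Every loop has weight at least $\delta$, and every loop in $X$ has weight at most $\sigma+\delta$. There are at most $m+(k+1)m\Delta\le m^3$ edges.

Let $S\subseteq P$ have size $j$, where $2\le j\le k$. By the definition of $\mu$, the edges containing $S$ have total initial weight at most
\begin{equation}\label{eq:codeg}
\omega\Delta_j(H)\le\omega\mu^{j-1}\Delta^{-(j-2)}\le\varepsilon^{j-1}.
\end{equation}
Let $\mathcal S$ consist of the sets $S\subseteq P$ with $2\le|S|\le k-1$ that lie in an active edge. When $k=2$, this family is empty.

For a live $x\in X$, let $\pi_x=1-\kappa_x$ be the total weight of the passive edges at $x$. By \eqref{eq:half} and $\delta\le\eta$,
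\begin{equation}\label{eq:pi}
1-2\eta\le2\pi_x(0)\le1+\sigma+4\eta .
\end{equation}
A passive edge $g\ni x$ can meet an active edge only in $x$. So $g$ is live as long as $x$ is, and $\kappa_g=\kappa_x$. By (A), at good times,
\begin{equation}\label{eq:passive}
\e^{-\eta}\lambda_x\le\frac{w_g(t)}{w_g(0)}\le\e^{\eta}\lambda_x
\qquad\text{and hence}\qquad
\e^{-\eta}\lambda_x\le\frac{\pi_x(t)}{\pi_x(0)}\le\e^{\eta}\lambda_x .
\end{equation}
Since $\pi_x(t)\le1$, it follows that
\begin{equation}\label{eq:lam}
\e^\eta\lambda_x\le\frac{2\e^{2\eta}}{1-2\eta}\le2\e^{5\eta}\le4 .
\end{equation}

\medskip
\textbf{Claim}. Conditions (i) and (ii) of Lemma~\ref{process} hold at every good time.
\medskip

First we have
\begin{equation}\label{eq:allP}
\rho_SW_S\le4\varepsilon^{|S|-1}\qquad\text{for all live }S\subseteq P\text{ with }2\le|S|\le k .
\end{equation}
For $|S|<k$ this is (B). For $|S|=k$, an active edge containing $S$ has the form $g=S\cup\{x\}$. By \eqref{eq:active} and \eqref{eq:lam}, it satisfies $\rho_Sw_g(t)\le\e^\eta\lambda_xw_g(0)\le4w_g(0)$. Summing over $g$ and using \eqref{eq:codeg} gives \eqref{eq:allP}.

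Two vertices $x\in X$ and $p\in P$ lie in at most one common edge, and such an edge contains another vertex $p'\in P$. In that case $d(x,p)\le d(p',p)$. So, for flatness, it suffices to bound $d(p',p)$ when $p,p'\in P$ have the same color $c$. If $c\in\mathcal C_1$, then \eqref{eq:allP} and $\lambda_{p'}\le\theta$ give $d(p',p)\le4\varepsilon\lambda_p$. If $c\notin\mathcal C_1$, then \eqref{eq:codeg}, \eqref{eq:passive}, and \eqref{eq:lam} give $d(p',p)\le4\varepsilon$. In both cases $d(p',p)\le\alpha s_p$ by \eqref{eq:slack}.

Now let $S\in\mathcal S$ and $u\notin S$ be live. If $u\in P$, then
\[
\rho_SW_{S\cup\{u\}}=\lambda_u\,\rho_{S\cup\{u\}}W_{S\cup\{u\}}\le(2/\delta)\,4\varepsilon^{|S|}=\alpha\varepsilon^{|S|-1}.
\]
If $u\in X$, then at most one live edge contains $S\cup\{u\}$. As $|S|<k$, such an edge contains some $p\in P\setminus S$. Then $W_{S\cup\{u\}}\le W_{S\cup\{p\}}$, and the previous bound applies. This proves the Claim.

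\medskip
By Lemma~\ref{process}, there is an outcome in which time $T$ is good. Give $e$ the color $c$ whenever $g_{e,c}$ was selected. The selected edges are pairwise disjoint, so this is a proper partial coloring satisfying (i).

For an uncolored edge $e$, let $w'(e,c)$ be the weight of $g_{e,c}$ at time $T$ if this edge exists and is passive. Otherwise let $w'(e,c)=0$. Then (ii) holds, and $\sum_{e\ni v}w'(e,c)\le1$ for all $v$ and $c$. By \eqref{eq:passive} and \eqref{eq:lam}, we have $w'\le2\e^{5\eta}\omega$.

Let $e$ be uncolored and write $x=x_e$. By \eqref{eq:slack}, \eqref{eq:active}, and \eqref{eq:lam},
\[
\kappa_x(T)\le4\e^{-T}(2/\delta)^k\le4\Delta^{-k-1}(\Delta/4)^k\le1/\Delta .
\]
The loop at $x$ has final weight at most $2\e^{5\eta}(\sigma+\delta)$. Therefore
\[
0\le 1-\sum_cw'(e,c)\le2\e^{5\eta}(\sigma+\delta)+1/\Delta\le2\e^{5\eta}(\sigma+2\delta),
\]
so $w'$ is a weighting of the required kind. Finally, by \eqref{eq:pi} and \eqref{eq:passive},
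\[
w'(e,c_0)\ge(1-\delta)\,\e^{-2\eta}\,\frac{2(1-1/\Delta)}{1+\sigma+4\eta}\,w(e,c_0)\ge2\e^{-9\eta-\sigma}w(e,c_0),
\]
where we used $1-\delta\ge\e^{-2\eta}$ and $1-1/\Delta\ge\e^{-\eta}$. \qed

Iterating Lemma~\ref{phase} leaves only a few uncolored edges at each vertex.

\begin{lemma}\label{almost}
Some edges of $H$ can be properly colored from the lists $L_0(e)\setminus\{c_0\}$ so that the uncolored subgraph has maximum degree at most $D_0:=8\e^{36}\mu/(\alpha\eta)$.
\end{lemma}

\pf For $i\ge0$, let
\[
\omega_i=\frac{(2\e^{5\eta})^i}{\Delta},\qquad\delta_i=\frac{8\mu\omega_i}{\alpha},\qquad\sigma_i=2i\delta_i .
\]
Then $\sigma_{i+1}=2\e^{5\eta}(\sigma_i+2\delta_i)$. Let $h$ be the least index with $\delta_h>\eta$. For $i<h$ we have $2^i/\Delta\le\delta_i\le\eta$, so $h\le2\log\Delta=2/\eta$. The numbers $\delta_i$ at least double at each step, so
\[
\sum_{i<h}\sigma_i\le2h\cdot2\eta\le8 .
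\]

Setting $w_0(e,c)=1/\Delta$ for $c\in L_0(e)$ gives an $(\omega_0,\sigma_0)$-weighting of $H$. Apply Lemma~\ref{phase} $h$ times, each time to the current uncolored subgraph. By (i) and (ii), no color is used in two different applications. So the combined partial coloring is proper.

Let $w_h$ be the final weighting. By (iii), every uncolored edge $e$ satisfies
\[
w_h(e,c_0)\ge\frac{2^h}{\Delta}\,\e^{-9\eta h-8}=\omega_h\,\e^{-14\eta h-8}\ge\e^{-36}\omega_h>\frac1{D_0}.
\]
Since $\sum_{e\ni v}w_h(e,c_0)\le1$, each vertex $v$ lies in at most $D_0$ uncolored edges. \qed

\noindent{\bf Proof of Theorem~\ref{main}.} Let $R=\lceil kD_0\rceil$. Then $R=O(\mu\log^4\Delta\log m)$ and $R\ge12\log m$. Suppose that every edge $e$ has a list $L(e)$ of size $\Delta+4R$.

Reserve each color independently with probability $2R/(\Delta+4R)$. By Chernoff's bound, the number of reserved colors in a given list lies outside $[R,3R]$ with probability at most $2\e^{-R/6}<1/m$. So we may assume that every list contains at least $R$ reserved colors and at least $\Delta$ unreserved colors.

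Let $L_0(e)$ consist of $\Delta-1$ unreserved colors from $L(e)$ and a new color $c_0$, and apply Lemma~\ref{almost}. Each uncolored edge meets fewer than $R$ other uncolored edges. Hence the coloring can be completed greedily with reserved colors. \qed

\section{Concluding remarks}

We first deduce the corollaries stated in Section 1.

\medskip
\noindent{\bf Proof of Corollary~\ref{cor-list}.} We have $\Delta\le m\le n^k$. Part (i) holds because $\mu(H)=1$ for a simple graph. For (ii), the bounds $\Delta_j(H)\le n^{k-j}$ give
\[
\Delta^{j-2}\Delta_j(H)\le n^{(k-1)(j-2)+k-j}=n^{(k-2)(j-1)},
\]
so $\mu(H)\le n^{k-2}$. For (iii), use $\Delta_j(H)\le\Delta_2(H)\le\Delta$. A Steiner triple system has $k=3$, $\Delta=(n-1)/2$, and $\Delta_2=1$. \qed

\noindent{\bf Proof of Corollary~\ref{cor-random}.} In almost every graph on $n$ vertices, the two largest degrees differ by at least $n^{1/3}$; see \cite[Chapter 3]{Bol}. Let $G$ be such a graph, let $v$ be its vertex of degree $\Delta=\Delta(G)$, and take any lists of size $\Delta$. Color the edges at $v$ greedily. Every other edge keeps at least $\Delta-2$ available colors, while $\Delta(G-v)\le\Delta-n^{1/3}$. By Corollary~\ref{cor-list}(i), the coloring extends to $G$. \qed

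\noindent{\bf Proof of Corollary~\ref{cor-regular}.} Let $w_i$ be the uniform distribution on the $nD/k$ edges of $F_i$, and let $\varepsilon=kn^{k-2}/D$. Note that $\varepsilon\ge1/n$. For a set $S$ of $j\geq 1$ vertices,
\[
w_i(S)\le\frac{kn^{k-j}}{nD}=\varepsilon n^{1-j}\le\varepsilon^j.
\]
If $j\ge2$, then also $\sum_iw_i(S)\le\varepsilon n^{2-j}\le\varepsilon^{j-1}$. Finally, $\sum_iw_i(\{v\})=rk/n\le1-C\varepsilon\log^2n$ for every vertex $v$. Since $m\le n^{k+1}$, Theorem~\ref{rainbow} applies when $C$ is large. \qed

Corollary~\ref{cor-list}(i) also holds for list total coloring. Indeed, if the vertices are colored greedily first, then each edge loses at most two colors.

We end with two questions. The first is whether $\log m$ can be replaced by a power of $\log\Delta$ in Theorem~\ref{main}. The correction $z^f$ can affect vertices far from $f$, so we used a union bound instead of the Local Lemma. As a result, Theorem~\ref{MR} remains stronger for graphs in which $\log n$ is much larger than $\sqrt\Delta$.

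The second is whether $\mu(H)$ can be replaced by $\Delta_2(H)$ when $k\ge3$. The two agree for multigraphs, and they have the same order when $H$ is a $k$-graph with $\Delta=\Omega(n^{k-1})$. When $\Delta_2=1$, our error term $\Delta^{1-1/(k-1)}$ marks the point at which a random greedy matching runs out of edges. Going substantially further seems to require a process that can undo its selections.

\begin{thebibliography}{99}
\small

\bibitem{BDGL} N. Bansal, D. Dadush, S. Garg, and S. Lovett, The Gram--Schmidt walk: a cure for the Banaszczyk blues, \emph{Proc. 50th ACM Symposium on Theory of Computing}, 2018.

\bibitem{BSVW} J. Blikstad, O. Svensson, R. Vintan, and D. Wajc, Online edge coloring is (nearly) as easy as offline, \emph{Proc. 56th ACM Symposium on Theory of Computing}, 2024.

\bibitem{Bol} B. Bollob\'as, \emph{Random Graphs}, 2nd ed., Cambridge University Press, 2001.

\bibitem{CFSS} A. Chaterjee, A. Ferber, M. Sales, and M. Shurman, Almost all 3-uniform hypergraphs are class 1, arXiv:2611.05622.

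\bibitem{CE} Y. Chen and R. Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, \emph{Proc. 63rd IEEE Symposium on Foundations of Computer Science}, 2022.

\bibitem{CGL} Y. Cheng, S. Glock, and A. Lane, On the factorization of Dirac hypergraphs, arXiv:2611.27781.

\bibitem{DP} M. Delcourt and L. Postle, Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings, arXiv:2204.08981.

\bibitem{EW} P. Erd\H{o}s and R. J. Wilson, On the chromatic index of almost all graphs, \emph{J. Combin. Theory Ser. B} 23 (1977), 255--257.

\bibitem{Gal} F. Galvin, The list chromatic index of a bipartite multigraph, \emph{J. Combin. Theory Ser. B} 63 (1995), 153--158.

\bibitem{GK} S. Gould and T. Kelly, Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs, arXiv:2511.11375.

\bibitem{HJ} R. H\"aggkvist and J. Janssen, New bounds on the list-chromatic index of the complete graph and other simple graphs, \emph{Combin. Probab. Comput.} 6 (1997), 295--313.

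\bibitem{Kahn} J. Kahn, Asymptotically good list-colorings, \emph{J. Combin. Theory Ser. A} 73 (1996), 1--59.

\bibitem{KKMO} D. Y. Kang, D. K\"uhn, A. Methuku, and D. Osthus, New bounds on the size of nearly perfect matchings in almost regular hypergraphs, arXiv:2010.04183.

\bibitem{LWY} H. Lu, Y. Wang, and X. Yu, Co-degree threshold for rainbow perfect matchings in uniform hypergraphs, arXiv:2111.00372.

\bibitem{MR} M. Molloy and B. Reed, Near-optimal list colorings, \emph{Random Structures Algorithms} 17 (2000), 376--402.

\bibitem{PS} N. Pippenger and J. Spencer, Asymptotic behavior of the chromatic index for hypergraphs, \emph{J. Combin. Theory Ser. A} 51 (1989), 24--42.

\bibitem{Rod} V. R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985), 69--78.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, \emph{J. Combin. Theory Ser. A} 116 (2009), 613--636.

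\bibitem{vdG} S. van de Geer, Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes, \emph{Ann. Statist.} 23 (1995), 1779--1801.

\bibitem{Viz} V. G. Vizing, On an estimate of the chromatic class of a $p$-graph, \emph{Diskret. Analiz} 3 (1964), 25--30.

\bibitem{Vu} V. H. Vu, New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help, \emph{Random Structures Algorithms} 17 (2000), 29--63.

\end{thebibliography}

\end{document}
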